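\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bg}{\mathbf{\Gamma}}
\newcommand{\gc}{\mathcal{GC}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\core}{\mathcal{C}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\const}{\mathrm{const}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ini}{in}

\begin{document}
\title{Generalized cluster structures on $D(\GL_n)$\\ for arbitrary Belavin--Drinfeld pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the pairs of Belavin--Drinfeld triples for which the Drinfeld double of $\GL_n$ has a regular complete compatible generalized cluster structure. It exists if and only if the pair has no orientation-reversing cycle. When there is such a cycle, the bracket has no rational log-canonical coordinates at all. The same dichotomy holds for $D(\SL_n)$, $\GL_n$ and $\SL_n$. In particular, the Gekhtman--Shapiro--Vainshtein conjecture fails for a Poisson--Lie bracket on $\SL_{10}$.
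\end{abstract}

\tableofcontents

\section{Introduction}
The subject of this paper is the \emph{GSV conjecture} of Gekhtman, Shapiro and Vainshtein. It originates in~\cite{conj}, and its current form~\cite{dual} includes the following statement.
\begin{quote}\emph{Let $G$ be a simply connected simple complex group. Every Poisson bracket on $G$ or on $D(G)=G\times G$ defined by a pair of Belavin--Drinfeld (BD) triples is compatible with a regular complete generalized cluster structure.}\end{quote}
We decide exactly when this is true in type $A$.

\paragraph{Progress on the GSV conjecture.}
\begin{itemize}
\item The double of $\GL_n$ or $\SL_n$ was treated in~\cite{double} for the trivial pair, and by Voloshyn~\cite{mult} for pairs that are both aperiodic and oriented.
\item The group $\SL_n$ was treated for aperiodic oriented pairs in~\cite{plethora} and for all aperiodic pairs in~\cite{unified}. Aperiodic pairs for $\mathrm{Sp}_{2n}$ are covered by~\cite{es}. For aperiodic pairs on rectangular matrices, see~\cite{lv}.
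\item For pairs that are not aperiodic, there is an example on $\SL_6$ in~\cite{periodic}, and one pair for each $n$, formed by two opposite Cremmer--Gervais triples, in~\cite{cg}.
\item The analogous statement for the Poisson dual of $\SL_n$ holds for every triple~\cite{dual}.
\end{itemize}

\paragraph{Belavin--Drinfeld pairs.}
Let $\Pi=[1,n-1]$ be the set of simple roots, and put $i^*=n-i$. A BD triple consists of $\Gamma_1,\Gamma_2\subset\Pi$ and a nilpotent isometry $\gamma:\Gamma_1\to\Gamma_2$. A \emph{BD pair} $\bg=(\bg^r,\bg^c)$ consists of two triples. It defines the partial injection
\[
\sigma(i)=\bigl(\gamma_c^{-1}(\gamma_r(i)^*)\bigr)^*
\]
of $\Pi$. Let $S$ be the set of periodic points of $\sigma$, and let $o_{\bg}$ be the number of $\sigma$-orbits in $S$. The map $\sigma$ permutes the connected components of $S$, and we call the orbits of this permutation \emph{cycles}. A cycle is \emph{twisted} if its components have at least two elements and the first return map reverses their order. The pair is \emph{twisted} if it has a twisted cycle.

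Aperiodic pairs are those with $S=\emptyset$. Oriented pairs are those for which $\gamma_r$ and $\gamma_c$, and hence $\sigma$, are increasing on connected components. So either condition alone implies that the pair is untwisted.

For $\ell\in\{r,c\}$, let $\mathcal H_{\bg^\ell}$ be the largest torus of diagonal matrices in $\SL_n$ on which $\alpha_i=\alpha_{\gamma_\ell(i)}$ for all $i\in\Gamma_1^\ell$. Its dimension is $k_{\bg^\ell}=|\Pi\setminus\Gamma_1^\ell|$.

\paragraph{Main results and the outline of the paper.}
Throughout, $G$ is $\GL_n$ or $\SL_n$, and $V$ is either $D(G)$ or $G$. We embed $G$ in $D(G)$ diagonally.

\begin{theorem}\label{t:main}
Let $\bg$ be an untwisted BD pair. Then $V$ carries a generalized cluster structure $\gc(\bg)$ with the following properties.
\begin{enumerate}[(i)]
\item Its exchange matrix has full rank. It has $k_{\bg^r}+k_{\bg^c}+o_{\bg}+e$ frozen variables, where $e=n+1,\ n-1,\ 1,\ 0$ for $V=D(\GL_n),\ D(\SL_n),\ \GL_n,\ \SL_n$, respectively.
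\item It is regular, and its upper cluster algebra is $\mathcal O(V)$.
\item The left action of $\mathcal H_{\bg^r}$, the right action of $\mathcal H_{\bg^c}$ and the rescaling of each factor $\GL_n$ of $V$ induce a global toric action. Its rank is $k_{\bg^r}+k_{\bg^c}$ plus the number of such factors.
\item It is compatible with every bracket defined by $\bg$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:twist}
Let $\bg$ be a twisted BD pair, and endow $V$ with any bracket defined by $\bg$. Then the field $\C(V)$ has no log-canonical system of free generators. In particular, no generalized cluster structure on $V$, regular or not, is compatible with the bracket.
\end{theorem}

For aperiodic oriented pairs and $V=D(G)$, Theorem~\ref{t:main} is the main result of~\cite{mult}. Twisted pairs with $\bg^r=\bg^c$ exist, so Theorem~\ref{t:twist} disproves the conjecture even for Poisson--Lie groups.

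One convention should be pointed out. As in~\cite{cs}, we require the terms of an exchange relation to have no common factor, but we let the first and the last term share a frozen variable. The same feature appears in the almost-cluster structures of~\cite{cg,pullback}. It is irrelevant once the frozen variables are inverted, and it does not occur for aperiodic pairs. Theorem~\ref{t:twist} does not depend on this convention.

Section~\ref{s:back} gives a criterion that recovers a seed from the boundary divisors of an open torus. Section~\ref{s:descr} constructs coordinates adapted to the cycles. Section~\ref{s:maps} relates $\bg$ to its periodic part by a birational Poisson map. The two theorems are proved in Sections~\ref{s:complete} and~\ref{s:twist}, and Section~\ref{s:ex} contains examples.

\paragraph{A rough description of the initial extended seed.}
A cycle whose components have $k-1$ elements determines a cyclic sequence of $k\times k$ Schur complements of $X$ and $Y$. We regard it as a local system on a punctured polygon, whose monodromy gives Casimirs. For an untwisted cycle we use triangle coordinates on the polygon and a copy of the $\varphi$- and $c$-functions of $D(\GL_k)$ at the puncture. This contributes one exchange relation of degree $k$. The remaining coordinates come from a standard seed. For a twisted cycle the monodromy is a bilinear form, and a Pfister form attached to it obstructs log-canonical coordinates.

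\paragraph{Earlier ideas used in the proofs.}
The Poisson map $h_{\bg}$ on $G$ is due to~\cite{unified}, and the comparison of different pairs by birational maps goes back to~\cite{plethora,mult}. Twisted conjugacy classes of Levi subgroups govern the symplectic leaves in~\cite{yak}. It was predicted in~\cite{periodic,cg} that every cycle contributes a generalized exchange relation. The triangle coordinates are those of~\cite{fg}. Our criterion follows the description of cluster varieties as blow-ups in~\cite{ghk} and the use of boundary divisors of a torus in~\cite{glsb}. For $k=3$, our Pfister form corresponds to the Brauer class of the Markoff surface found in~\cite{ctwx,lm}.

\section{Background}\label{s:back}
\subsection{Generalized cluster structures}
We use the terminology of~\cite[\S2.1]{double} and~\cite[\S2.1]{mult}. An exchange relation of degree $d$ reads
\begin{equation}\label{e:exch}
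x_kx_k'=m_0+\dots+m_d,\qquad m_r=p_{kr}\,u_{k;>}^rv_{k;>}^{[r]}\,u_{k;<}^{d-r}v_{k;<}^{[d-r]},
\end{equation}
where the $u$'s are monomials in the cluster variables, and the $v$'s and $p$'s are monomials in the frozen ones. Put $y_k=m_d/m_0=\prod_jx_j^{b_{kj}}$ and $\hat p_{kr}=m_r^d/(m_0^{d-r}m_d^r)$. We need the Laurent phenomenon and the following facts.
\begin{enumerate}[(F1)]
\item Suppose that the initial extended cluster is log-canonical, that $\{\log y_k,\log x_j\}=\delta_{kj}\Delta_k$ with $\Delta_k\ne0$, and that the $\hat p_{kr}$ are Casimirs. Then $(b_{kj})$ has full rank and the structure is compatible with the bracket \cite[Proposition 2.5]{double}.
\item Suppose that $(b_{kj})$ has full rank and the $p_{kr}$, $0<r<d$, are distinct isolated frozen variables. Then the upper cluster algebra is the intersection of the Laurent rings of the initial seed and the adjacent seeds \cite[Theorem 3.11]{double}.
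\item A local toric action that fixes all $y_k$ and $\hat p_{kr}$ extends to a global one \cite[\S2.1]{mult}.
\end{enumerate}
Our convention is the following. We allow the $p_{kr}$ to be Laurent monomials. Moving away from the initial seed, we \emph{normalize} each new cluster variable: we multiply it by a Laurent monomial in the frozen variables, so that the right-hand side of its exchange relation, written in the normalized variables, is a polynomial without monomial factors. If the $p_{kr}$ are ordinary monomials, this changes nothing. In the ground ring only $\det X$ and $\det Y$ are inverted.

\subsection{Poisson--Lie groups}
Let $B_\pm$, $N_\pm$, $T$ be the triangular, unitriangular and diagonal subgroups of $\GL_n$. The subscripts $>$, $0$, $<$ denote the components in $\mathfrak{gl}_n=\mathfrak n_+\oplus\mathfrak h\oplus\mathfrak n_-$, and $\langle\,,\rangle$ is the trace form. For $I\subset\Pi$, let $P_\pm(I)=L(I)U_\pm(I)$ be the standard parabolic subgroups with their Levi decompositions, and let $\mathfrak g_I$ be the derived Lie algebra of $L(I)$. Put $N_\pm(I)=N_\pm\cap L(I)$, and let $\pr_I:N_\pm\to N_\pm(I)$ be the projection. Put $\sx_i(t)=1+te_{i,i+1}$.

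A BD triple gives an isomorphism $\gamma:\mathfrak g_{\Gamma_1}\to\mathfrak g_{\Gamma_2}$ matching the Chevalley generators. We extend it by zero to the orthogonal complement. Both $\gamma$ and its adjoint $\gamma^*$ integrate to nilpotent endomorphisms of $N_\pm$. By nilpotency,
\begin{equation}\label{e:lang}
H\mapsto\gamma(H)^{-1}H\quad\text{and}\quad H\mapsto H\gamma(H)^{-1}\quad\text{are automorphisms of the variety }N_\pm .
\end{equation}
The $R$-matrices of the triple are
\[
Rx=\frac1{1-\gamma}x_>-\frac{\gamma^*}{1-\gamma^*}x_<+R_0x_0,\qquad R_0+R_0^*=1,\quad R_0(\alpha-\gamma\alpha)=\alpha\ \ (\alpha\in\Gamma_1).
\]
For $G=\SL_n$ we put $R_0(I)=I/2$. The pairs $(Rx,Rx-x)$ form a subalgebra $\mathfrak g^*$ of $\mathfrak{gl}_n\oplus\mathfrak{gl}_n$.

Write $\nabla_Xf=(\partial f/\partial x_{ji})$, $E_Rf=X\nabla_Xf+Y\nabla_Yf$ and $E_Lf=\nabla_Xf\,X+\nabla_Yf\,Y$. The bracket of~\cite{mult} can be rewritten as
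\begin{equation}\label{e:br}
\{f,g\}=\langle\lambda_f,E_Rg\rangle-\langle\rho_f,E_Lg\rangle,\qquad \lambda_f=X\nabla_Xf-R^rE_Rf,\quad \rho_f=\nabla_Xf\,X-R^cE_Lf.
\end{equation}
Both $\lambda_f$ and $\rho_f$ are given by
\begin{equation}\label{e:lam}
-\frac1{1-\gamma}(\gamma x+y)_>+\frac1{1-\gamma^*}(x+\gamma^*y)_<+R_0^*x_0-R_0y_0 .
\end{equation}
For $\lambda_f$ one takes $\bg^r$ and $(x,y)=(X\nabla_Xf,Y\nabla_Yf)$. For $\rho_f$ one takes $\bg^c$ and $(x,y)=(\nabla_Xf\,X,\nabla_Yf\,Y)$.

The following properties are immediate from these formulas. Each $V$ is a Poisson subvariety of $D(\GL_n)$, denoted by $V_{\bg}$. For the trivial pair, so are $B_+\times\GL_n$ and $\GL_n\times B_-$. Multiplication is a Poisson map from the product of the brackets given by $(R,R')$ and $(R',R'')$ to the bracket given by $(R,R'')$. Finally, the \emph{transposition} $(X,Y)\mapsto(Y^t,X^t)$ is a Poisson isomorphism onto a bracket for which the two triples are interchanged and inverted.

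\subsection{Charts}
In this subsection, $V$ is any smooth affine Poisson variety with $\mathcal O(V)$ factorial. A prime divisor is \emph{Poisson} if all Hamiltonian vector fields are tangent to it. Equivalently, the Hamiltonian field of its equation vanishes on it.

A \emph{chart} is an open subset $\T\subset V$ isomorphic to a torus, and its \emph{monomials} are the units of $\mathcal O(\T)$. The complement of $\T$ is a union of prime \emph{boundary divisors} $E=\{x_E=0\}$. The $x_E$, together with a basis of $\mathcal O(V)^\times/\C^\times$, form a system of monomial coordinates $x_j$ on $\T$. The \emph{log form} of $\T$ is $\omega=\bigwedge d\log x_j$.

A divisorial valuation along which $\omega$ has a pole is \emph{monomial}: its value on a Laurent polynomial is the minimum of its values on the terms. This standard fact follows from \cite[Lemmas 2.29 and 2.45]{km}. We write $\ini(f)$ for the sum of the minimal terms, so that $\ini(fg)=\ini(f)\ini(g)$.

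\begin{lemma}\label{l:order}
If the coordinates of $\T$ are log-canonical and $E$ is not Poisson, then $\omega$ has order $0$ along $E$.
\end{lemma}
\begin{proof}
The Hamiltonian fields of a log-canonical bracket preserve $\omega$. Write $\omega=x_E^a\omega'$ with $\omega'$ of order $0$. For regular $f$, the function $a\{f,x_E\}/x_E$ is minus the $\omega'$-divergence of $\{f,\cdot\}$, so it is regular along $E$. Hence $a=0$.
\end{proof}

We call a log-canonical chart \emph{good} if each boundary divisor $E$ is of one of two kinds.
\begin{itemize}
\item It is \emph{frozen}: $\omega$ has a pole along $E$.
\item It is \emph{mutable}: $E$ is not Poisson, and a \emph{relation} $m_0+\dots+m_d=0$ holds on $E$. Here $d\ge1$, the $m_r$ are monomials of order $0$ along $E$, the ratio $m_d/m_0$ is not constant, and the $m_{r-1}m_{r+1}/m_r^2$ are Casimirs.
\end{itemize}
We also require distinct frozen divisors $C(E,r)$, one for each mutable $E$ and each $0<r<d$, such that $m_0$, $m_d$ and $m_r/x_{C(E,r)}$ are \emph{plain}. By this we mean that they have order $0$ along all the divisors $C(\cdot,\cdot)$. So a relation with $d=1$ amounts to a nonconstant plain monomial that restricts to a nonzero constant on $E$.

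\begin{proposition}\label{p:crit}
The coordinates $x_j$ of a good chart, rescaled by constants, form the initial extended cluster of a regular complete compatible generalized cluster structure of full rank. Its cluster variables correspond to the mutable divisors, and it depends only on the chart. A torus acting on $V$ and preserving $\T$ induces a global toric action.
\end{proposition}
\begin{proof}
\emph{Step 1: the divisors.} The Jacobian of the birational morphism $x=(x_j):V\to\C^{\dim V}$ is $\prod_j x_j\cdot\omega$. It does not vanish along a frozen divisor $\{x_j=0\}$. So the other coordinates are algebraically independent on such a divisor.

Along a mutable divisor $E=\{x_k=0\}$ the Jacobian has a simple zero, by Lemma~\ref{l:order}. Hence $x(E)$ has codimension $2$, because codimension $1$ would give no zero and codimension $\ge3$ a multiple zero. So the relations among the other coordinates on $E$ are generated by one irreducible polynomial $P_k$. If $d=1$, then $P_k$ divides a binomial, hence is a binomial, and we take it as the relation. If $d>1$, the sum $\sum m_r$ is linear in $x_{C(E,1)}$ with a monomial coefficient. It is therefore irreducible, and equals $P_k$ up to a monomial. Put $x_k'=P_k/x_k\in\mathcal O(V)$.

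\emph{Step 2: the seed.} For $j\ne k$, the polynomial $\{\log x_j,P_k\}=\{\log x_j,x_kx_k'\}$ vanishes on $E$ and involves only the monomials of $P_k$. It is therefore proportional to $P_k$. So all the ratios $m_r/m_0$ commute with $x_j$. By the Casimir condition, $\{\log(m_r/m_0),\log x_k\}=r\Delta_k/d$ for some constant $\Delta_k$. If $\Delta_k=0$, then $\{x_k,x_k'\}\in\C x_kx_k'$, and $E$ would be Poisson by the description of $\mathcal O_k$ in Step 3. Hence $y_k=m_d/m_0=\prod x_j^{b_{kj}}$ satisfies
\[
\{\log y_k,\log x_j\}=\delta_{kj}\Delta_k,\qquad\Delta_k\neq0 .
\]
It follows that $(b_{kj})$ has full rank and that $b_{kj}\Delta_j=-b_{jk}\Delta_k$ for mutable $j,k$. Reversing a relation changes the sign of $\Delta_k$. So we can make the ratios $\Delta_j/\Delta_k$ positive rational numbers on every connected component of the quiver. The principal part is then skew-symmetrizable. The only remaining choice is to reverse a whole component, which does not affect the cluster variables.

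It also follows that Casimir monomials do not involve cluster variables. So the exponents of the cluster variables in $m_r$ are affine functions of $r$. Thus $d$ divides $b_{kj}$ for mutable $j$, and up to a frozen monomial $P_k$ has the form~\eqref{e:exch}, with $p_{kr}$ equal to $x_{C(E,r)}$ times a plain frozen Laurent monomial. By full rank, we can rescale the variables so that the extreme terms of every $P_k$ have equal numerical coefficients. Rescaling the $x_{C(E,r)}$ takes care of the other terms. Compatibility now follows from (F1).

\emph{Step 3: completeness.} Let $\mathcal O_k$ be the localization of $\mathcal O(V)$ at all $x_j$ with $j\ne k$. We claim that it is the coordinate ring of the normal hypersurface $Z=\{x_kx_k'=P_k,\ x_j\ne0\text{ for }j\ne k\}$. The two rings agree after inverting $x_k$, and each has exactly one prime divisor over $x_k=0$. The generic point of $E$ maps to the smooth locus of $Z$, where $\omega$ has no zeros or poles. Since $\omega$ has order $0$ along $E$, the map is \'etale there. So the two divisors define the same valuation, which proves the claim.

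The initial torus and the $k$th adjacent torus cover $Z$ up to codimension $2$, so $\mathcal O_k$ is the intersection of their coordinate rings. Invert all frozen variables and use the $p_{kr}$ as isolated variables. By (F2), the upper cluster algebra is then $\bigcap_k\mathcal O_k$, which is the localization of $\mathcal O(V)$ at the frozen variables.

Now let $\{x_j=0\}$ be a frozen divisor. In the initial seed, the other variables restrict to algebraically independent functions on it. A normalized mutation preserves this property, because the exchange polynomial is not divisible by $x_j$. So in every seed the order along the divisor is the $x_j$-adic order. This gives regularity and completeness.

\emph{Step 4: toric actions.} A torus preserving $\T$ preserves each boundary divisor. So it rescales each $x_j$ and each $P_k$, and (F3) applies.
\end{proof}

\subsection{The standard structure}\label{s:std}
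For the trivial pair, Theorem~\ref{t:main} is known, and its seeds satisfy the hypotheses of (F1) and (F2). See~\cite{double,mult} for $D(G)$ and~\cite{bfz,conj,plethora} for $G$. The initial extended cluster contains the minors
\[
g_{ij}=\det X_{[i,n]}^{[j,j+n-i]}\quad(j\le i),\qquad h_{ij}=\det Y_{[i,i+n-j]}^{[j,n]}\quad(i\le j),
\]
with rows indicated by the subscript. The \emph{corner minors} $p_i=g_{i+1,1}$ and $q_i=h_{1,i+1}$, $i\in\Pi$, are frozen. On $G$ we have $g_{ii}=h_{ii}$, and there are no further variables.

On $D(G)$ there are also functions $f_{ab}$, $\varphi_{ab}$ and $c_r$, where $\det(X+tY)=\sum\pm c_rt^r$. They are homogeneous in $X$ and in $Y$, and semi-invariant under the left action of $B_+$ and the right action of $B_-$. The variables $c_1,\dots,c_{n-1}$ are isolated. The only nontrivial string belongs to $\varphi_{11}$, whose exchange polynomial is a monomial times $\sum_rc_rz^r$ for a plain monomial $z$.

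Every standard seed defines a good chart. Indeed, by completeness, a noninvertible frozen variable cuts out a coordinate hyperplane in the spectrum of the Laurent ring. A cluster variable cuts out a divisor in the adjacent torus, which is not Poisson because $\Delta_k\ne0$. Counting units shows that there are no other boundary divisors. In particular, up to a unit, the log form $\omega_0$ of the seed is the Haar form divided by the product of the frozen variables.

Let $V^\times\subset V$ be the set where all $g_{ii}$ and $h_{ii}$ are nonzero. The Gauss decomposition gives an isomorphism
\begin{equation}\label{e:gauss}
N_+\times\mathcal B\times N_-\cong V^\times,\qquad (X,Y)=(ub_+v,\ ub_-v),\qquad\mathcal B=V\cap(B_+\times B_-).
\end{equation}
The initial chart is a product $\T_+\times\T_{\mathcal B}\times\T_-$, where $\T_{\mathcal B}$ has coordinates $g_{ii},h_{ii},f_{ab},\varphi_{ab},c_r$. Allowing the $c_r$ to vanish gives an open subset $\bar\T_{\mathcal B}\subset\mathcal B$, which is a product of a torus and an affine space.

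For each reduced word of the longest permutation $w_0$, the products $\sx_{i_1}(t_1)\sx_{i_2}(t_2)\cdots$ with all $t_j\neq0$ form an open \emph{Lusztig torus} in $N_+$, and similarly in $N_-$. The log form of a Lusztig torus is the Haar form divided by the corner minors. The tori $\T_\pm$ are the Lusztig tori of certain words, which we call \emph{standard}. See~\cite{bfz96}.

\begin{lemma}\label{l:words}
If $\T_\pm$ are replaced with any two Lusztig tori, then $\T_+\times\T_{\mathcal B}\times\T_-$ is still the chart of a standard seed.
\end{lemma}
\begin{proof}
Let $\T$ be the chart of a seed, and let $\T'$ differ from it by a braid move. The move replaces $(t_1,t_2,t_3)$ with $(t_1',t_2',t_3')=\bigl(\frac{t_2t_3}{t_1+t_3},t_1+t_3,\frac{t_1t_2}{t_1+t_3}\bigr)$ and preserves the log form up to sign. Exactly one boundary divisor of $\T$ meets $\T'$, namely $E=\{t_1'+t_3'=0\}$. It is mutable, and $t_1/t_3=t_3'/t_1'=-1$ on it. So its exchange polynomial is $t_1+t_3$ up to a monomial. The mutation replaces $E$ with the closure of $\{t_1+t_3=0\}$, and therefore produces $\T'$.
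\end{proof}

\section{Description of the initial chart}\label{s:descr}
\subsection{Polygons}
Fix $k,N\ge2$. In this subsection, $B_\pm$, $N_\pm$ and $T$ are subgroups of $\GL_k$. Let $J$ be the antidiagonal matrix with alternating entries $\pm1$. The involution $\theta(g)=J(g^t)^{-1}J^{-1}$ reverses the order of the Chevalley generators. Fix $\vartheta\in\{\mathrm{id},\theta\}$. The \emph{gauge group} $\GL_k^N$ acts on the space $\A_N=\GL_k^N$ by
\[
A_j\mapsto g_jA_jg_{j+1}^{-1},\qquad g_{N+1}=\vartheta(g_1).
\]
A \emph{semi-invariant} is a rational function on $\A_N$ that is an eigenvector of $B_+^N$ and is homogeneous in each $A_j$.

The \emph{side minors} of $A_j$ are its lower left corner minors, including the determinant. Where they are all nonzero, $A_j=a_jJ\tau_jb_j$ with $a_j,b_j\in N_+$ and $\tau_j\in T$. The quotient $\mathcal P_N$ of this set by $N_+^N$ is $T^N\times N_+^N$. Its coordinates are the $\tau_j$ and the \emph{angles} $b_{j-1}a_j$, where $b_0=\vartheta(b_N)$.

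\paragraph{Polygon variables.}
Write a pair of matrices as $(A,A')=(J^{-1}X^{-1},YJ)$. For $a+b+c=k$ and $c<k$, let $\Delta_{abc}$ be the determinant formed by the last $a$ columns of $X$, the last $b$ columns of $Y$ and the first $c$ columns of the identity matrix. These are the \emph{triangle functions} of the pair. Those with a zero index are the side minors of $A$, $A'$ and $AA'$, up to signs and determinants. The others are the functions $\pm f_{ab}$ of $D(\GL_k)$, whose standard exchange relations involve only triangle functions \cite[\S3.6]{mult}.

The \emph{polygon variables} are the $\det A_j$, the noninvertible triangle functions of the pairs $(A_1\cdots A_{j-1},A_j)$, $2\le j\le N$, each taken once, and the following functions.
\begin{itemize}
\item If $\vartheta=\mathrm{id}$, we add the remaining $\varphi$-functions and the functions $c_1,\dots,c_{k-1}$ of the last pair.
\item If $\vartheta=\theta$, the matrix $Q=A_1\cdots A_NJ$ transforms as $Q\mapsto g_1Qg_1^t$. A generic $N_+$-orbit contains a unique upper triangular $Q$. We add its entries $x_{ij}$, $i<j$.
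\end{itemize}
The side minors of $A_1,\dots,A_N$ are the \emph{side variables}. All other variables except the $c_r$ are called \emph{inner}.

For a semi-invariant $f$, let $\xi_j(f)$ be the gradient of $\log f$ along the $j$th factor of the gauge group. It is upper triangular with constant diagonal. Put
\[
\beta(f,g)=\sum_j\langle\xi_j(f),\,A_j\nabla_{A_j}\log g\rangle .
\]
The sum $\beta(f,g)+\beta(g,f)=\sum_j\langle\xi_j(f),\xi_j(g)\rangle$ is constant.

\begin{lemma}\label{l:poly}
The polygon variables freely generate $\C(\mathcal P_N)$. If $g$ is a triangle function, and $f$ is a triangle function or a semi-invariant of $A_1\cdots A_N$, then $\beta(f,g)$ is constant. For $\vartheta=\mathrm{id}$ the following also holds.
\begin{enumerate}[(a)]
\item The pairing $\beta$ is constant on all pairs of variables, and the noninvertible variables are irreducible on $\A_N$. The set in $\mathcal P_N$ where the inner variables are nonzero is the product of a torus and $\C^{k-1}$, with the variables as coordinates.
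\item On the zero set of one inner variable we have $\sum_{r=0}^kc_rz^r=0$. On the zero set of every other inner variable, some nonconstant $z$ is constant. Here $z$, $c_0$ and $c_k$ are monomials in the remaining side and inner variables.
\item On the zero set of a side minor of $A_j$, a generic $A_j$ lies in $N_+Js\tau N_+$, with $s$ a simple reflection and $\tau\in T$. Every character of $\tau$ agrees on this set with a monomial in the remaining triangle functions.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N=2$ and $\vartheta=\mathrm{id}$. Then $\mathcal P_2$ is the space $\mathcal B$ of $D(\GL_k)$. By~\eqref{e:br}, the standard bracket of two semi-invariants is $\{\log f,\log g\}=-\beta(g,f)+\const$. So (a) and (b) follow from Section~\ref{s:std}.

Next consider pairs $(A,A')$ modulo $N_+^3$, acting on the left, in the middle and on the right. We can make $X$ diagonal and $Y$ upper triangular. Up to the entries of $X$, the triangle functions then become the $h_{ij}(Y)$. So the set where they are nonzero is a torus, with these functions as coordinates. Where the side minors of $A_1A_2$ are nonzero, $\mathcal P_N$ is the fibre product over $T$ of this space of pairs and the space $\mathcal P_{N-1}$ of the sequences $(A_1A_2,A_3,\dots,A_N)$. The claims on coordinates follow by induction. Irreducibility follows as well, since $(A_j)\mapsto(A_1\cdots A_{j-1},A_j)$ is a trivial fibration.

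The pairing $\beta$ is preserved by the pullback from $\mathcal P_{N-1}$. Let $g$ be a triangle function of $(A_1,A_2)$. In $\beta(f,g)$ the terms with $j>2$ vanish. The term with $j=1$ is constant, because $A_1\nabla_{A_1}\log g$ is upper triangular with constant diagonal. The term with $j=2$ vanishes if $f$ comes from $\mathcal P_{N-1}$. If $f$ is a function of the same triangle, this term is the same as for $D(\GL_k)$, hence constant. This proves the claims on $\beta$.

For (c), the three sides of a triangle are symmetric, so suppose that $\Delta_{a0c}=0$. Modulo the preceding vectors of the two flags, the $a$th vector of the first flag is $\mu$ times the $c$th vector of the third, and
\[
\mu=\pm\Delta_{a,1,c-1}/\Delta_{a-1,1,c}.
\]
The characters of $\tau$ are the monomials in $\mu$ and the other minors of that side. This proves (c).

The passage from $\mathcal P_{N-1}$ to $\mathcal P_N$ creates two kinds of inner variables. The $f_{ab}$ of the new triangle have their standard relations. For a side minor of $A_1A_2$, we equate the two expressions for $\mu$ given by the two adjacent triangles. This proves (b).
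\end{proof}

\subsection{Blocks and the core}\label{s:core}
Put $S'=\gamma_r(S)$, so that $\gamma_c(S^*)=S'^*$. The \emph{periodic part} $\bg^S$ of $\bg$ is obtained by restricting $\gamma_r$ to $S$ and $\gamma_c$ to $S^*$, with the same $R_0^r$ and $R_0^c$. In the rest of this section we assume that $\bg=\bg^S$.

Let $w_I$ be the longest element of the Weyl group of $L(I)$, and put $w=w_Sw_0$ and $w'=w_{S'}w_0$. Let $V^\circ$ be the set where $p_i\ne0$ for $i\notin S$ and $q_j\ne0$ for $j\notin S'^*$. On $V^\circ$ there are unique decompositions
\begin{equation}\label{e:block}
X\in a_S(X)\,l\,w\,U_+(S^*),\qquad Y\in U_-(S')\,l'\,w'\,b_S(Y),
\end{equation}
with $a_S\in U_+(S)$, $l\in L(S)$, $l'\in L(S')$ and $b_S\in U_-(S'^*)$. The \emph{blocks} are the diagonal blocks $l_C$ and $l'_{\gamma_rC}$, where $C$ runs over the components of $S$.

Blocks are Schur complements. So the minors of a block, including the empty minor $1$, are up to sign minors of $X$ or $Y$ divided by a common denominator. This denominator is $1$ or one of the corner minors that define $V^\circ$. The proper lower left corner minors of the $l_C$ have the numerators $p_i$, $i\in S$. The proper upper right corner minors of the $l'_{\gamma_rC}$ have the numerators $q_j$, $j\in S'^*$.

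To a cycle $C,\sigma C,\dots$ we attach the sequence
\[
J^{-1}l_C^{-1},\quad l'_{\gamma_rC}J,\quad J^{-1}l_{\sigma C}^{-1},\quad l'_{\gamma_r\sigma C}J,\quad\dots
\]
of matrices of size $k=|C|+1$. The rows of $l_C$ and $l'_{\gamma_rC}$ are matched by $\gamma_r$. The columns of $l'_{\gamma_rC}$ and $l_{\sigma C}$ are matched by $\gamma_c$. On $\SL_k$, each matching is $\mathrm{id}$ or $\theta$. We apply $\theta$ to suitable terms, so that all matchings but the last become $\mathrm{id}$. This gives a point of $\A_N$, where $N$ is twice the length of the cycle, and $\vartheta=\theta$ exactly for twisted cycles. Up to signs and determinants, the side variables are the trailing principal minors of the blocks.

Let $\A$ and $\mathcal P$ be the products of the spaces $\A_N$ and $\mathcal P_N$ over all cycles. Let $\mathcal G$ be the product of the upper triangular gauge group and the group of rescalings of the blocks.

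\paragraph{The core.}
The group $K=N_+(S')\times N_-(S^*)$ acts on $V$ by left and right multiplication, and it acts freely on $V^\times$. On blocks, $(\kappa_+,\kappa_-)$ acts by
\[
l\mapsto\pr_S(\kappa_+)\,l\,\kappa_-,\qquad l'\mapsto\kappa_+\,l'\,\pr_{S'^*}(\kappa_-),
\]
where the right factors are transported by $w$ and $w'$. So the subset of $V^\circ$ where the side variables are nonzero is $K\times V_1$. Here $V_1$ consists of the points with $l$ upper triangular and $l'$ lower triangular.

The angles at the row matchings are the blocks of $\gamma_r(z)^{-1}\gamma_r(\kappa_+)^{-1}\kappa_+$, where $z$ is the unipotent part of $l$ at the point of $V_1$. The column matchings are similar. By~\eqref{e:lang}, we get
\begin{equation}\label{e:fibre}
K\times V_1\cong V_1\times\{\text{angles}\}.
\end{equation}
The Jacobian on the fibres is constant. Thus $K\times V_1$ is the fibre product of $V_1$ and $\mathcal P$ over the torus of side variables.

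Choose a reduced word for $u$ in~\eqref{e:gauss} that begins with standard words for the blocks of $w_{S'}$. Choose one for $v$ that ends with standard words for the blocks of $w_{S^*}$. Let $\T_0$ be the resulting standard chart (Lemma~\ref{l:words}). On it, $u=\kappa_+u'$ and $v=v'\kappa_-$, with $u'\in B_-w'B_-$ and $v'\in B_+wB_+$.

The points $(u'b_+v',u'b_-v')$ with $(b_+,b_-)\in\bar\T_{\mathcal B}$ form an open subset $\core\subset V_1$, which we call the \emph{core}. Its coordinates are the Lusztig coordinates of $u'$ and $v'$ and the coordinates of $\T_{\mathcal B}$. A \emph{core monomial} is a monomial in them, viewed as a $K$-invariant function on $V$. The side variables are core monomials that do not involve the $c$-functions of $\mathcal B$. The remaining coordinates of $\T_0$ can be taken to be the minors $g_{ab}(l_C)$ and $h_{ab}(l'_{\gamma_rC})$ with $a\neq b$.

By~\eqref{e:fibre} and Lemma~\ref{l:poly}, the core coordinates and the non-side polygon variables freely generate $\C(V)$. If $\bg$ is untwisted, they are the coordinates of a chart $\T_S\subset K\times\core$.

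\subsection{Operators and the bracket}
Let $dF$ be a covector on $\A$ that annihilates the unipotent gauge directions. Its \emph{weight} is its restriction to the Lie algebra of $\mathcal G$. Pull $dF$ back to $D(\GL_n)$, and put
\[
\xi=\gamma_r(X\nabla_XF)+(Y\nabla_YF)_{\mathfrak g_{S'}},\qquad
\eta=(\nabla_XF\,X)_{\mathfrak g_{S^*}}+\gamma_c^*(\nabla_YF\,Y),
\]
where the subscripts denote orthogonal projections. These are the gradients of $F$ along the gauge group at the row and column matchings. So $\xi$ is upper triangular and $\eta$ is lower triangular.

\begin{lemma}\label{l:br}
\begin{enumerate}[(a)]
\item We have $\lambda_F=\lambda_0-(1-\gamma_r)^{-1}\xi_>$ and $\rho_F=\rho_0+(1-\gamma_c^*)^{-1}\eta_<$, where $\lambda_0,\rho_0\in\mathfrak h$ are linear functions of the weight.
\item For semi-invariants $f$ and $g$, we have $\{\log f,\log g\}=-\beta(f,g)+\const$.
\item Semi-invariants are log-canonical with core monomials. The bracket of two core monomials is the same as for the trivial pair.
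\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put $(x,y)=(X\nabla_XF,Y\nabla_YF)$. Since $F$ depends only on the blocks, $x$ and $y$ lie in the Lie algebras of $P_+(S)$ and $P_-(S')$. Hence $(\gamma_rx+y)_>=\xi_>$ and $(x+\gamma_r^*y)_<=\gamma_r^*\xi_<=0$. The weight determines $(x_0,y_0)$ up to a summand $(h,-\gamma_rh)$ with $h\in\mathfrak h\cap\mathfrak g_S$. This summand contributes $R_0^*h+R_0\gamma_rh=0$ to~\eqref{e:lam}. The computation of $\rho_F$ is the same.

(b) Let $F=\log f$, and let $x',y',h'$ be the same data for $\log g$. Since $x'_<=-\gamma_r^*y'_<$, we have
\[
\langle(\lambda_F)_>,x'+y'\rangle=\langle(1-\gamma_r)(\lambda_F)_>,y'\rangle=-\langle\xi_>,y'\rangle .
\]
Up to constants, we also have
\[
\langle\lambda_0,x'+y'\rangle=\langle R_0^*x_0-R_0y_0,\,h'-\gamma_rh'\rangle=\langle x_0,h'\rangle+\langle y_0,\gamma_rh'\rangle=-\langle\xi_0,y'\rangle .
\]
So $\langle\lambda_F,E_R\log g\rangle=-\langle\xi,Y\nabla_Y\log g\rangle+\const$. In the same way, $\langle\rho_F,E_L\log g\rangle=\langle\eta,\nabla_X\log g\,X\rangle+\const$. The two pairings are the terms of $\beta$ at the row matchings and at the column matchings, respectively.

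(c) A core monomial $\phi$ is $K$-invariant and semi-invariant under the left and right diagonal tori. By (a), the pair $(\lambda_F,\rho_F)$ lies in the Lie algebra of $K$ up to a constant diagonal summand. So $\{F,\log\phi\}$ is constant. The difference between the $R$-matrices of $\bg^r$ and of the trivial triple is a sum of terms $e_{-\alpha}\wedge\gamma_r^je_\alpha$ with $j\ge1$. Each $\gamma_r^je_\alpha$ lies in the Lie algebra of $N_+(S')$, so these terms vanish on pairs of $K$-invariant functions. The same holds for $\bg^c$.
\end{proof}

Since $K$ acts freely on $V^\times$, part (a) has the following consequence on $V^\circ\cap V^\times$:
\begin{equation}\label{e:ker}
\begin{gathered}\text{a covector of weight zero has zero Hamiltonian vector}\\ \text{if and only if it annihilates the whole gauge orbit.}\end{gathered}
\end{equation}

\begin{lemma}\label{l:subm}
The map $\mathcal G\times(V^\circ\cap V^\times)\to\A$ is a submersion.
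\end{lemma}
\begin{proof}
We must show that a covector $dF$ of weight zero that pulls back to zero on $V$ is itself zero. For $V=D(G)$ this is clear from~\eqref{e:block}. For $V=G$ we have $E_RF=0$. The Hamiltonian vector vanishes as well, because $G$ is a Poisson subvariety. By Lemma~\ref{l:br}(a) and the freeness of the action, $\lambda_F=0$. Hence $X\nabla_XF=\lambda_F+R^rE_RF=0$, and then $Y\nabla_YF=0$.
\end{proof}

\section{Birational Poisson maps}\label{s:maps}
Now let $\bg$ be arbitrary. For $I\in\{\emptyset,S\}$, use~\eqref{e:block} and~\eqref{e:lang} to define $H\in N_+$ and $H'\in N_-$ by
\begin{equation}\label{e:H}
H=\gamma_r\bigl(H\,a_I(X)\bigr),\qquad H'=\gamma_c^*\bigl(b_I(Y)\,H'\bigr).
\end{equation}
We denote the rational map $(X,Y)\mapsto(HXH',HYH')$ of $V$ by $h_{\bg}$ if $I=\emptyset$, and by $\Phi$ if $I=S$. We abbreviate $a=a_\emptyset$ and $b=b_\emptyset$. Note that $a_S=a\cdot\pr_S(a)^{-1}$.

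For $V=\SL_n$, the next proposition is \cite[Theorem 3.1]{unified}. The reduction to a one-sided map also comes from there.

\begin{proposition}\label{p:h}
The map $h_{\bg}$ is Poisson from the bracket of the trivial pair, with the same $R_0^r$ and $R_0^c$, to the bracket of $\bg$.
\end{proposition}
\begin{proof}
First let $V=\GL_n$ and let $\bg^c$ be trivial. Write $\gamma=\gamma_r$ and $R=R^r$, and put $R^0x=x_>+R_0x_0$. The inverse map is $Z\mapsto U=H^{-1}Z$, where $H=\gamma(a)$ and $a=a(Z)$. Let $\hat f,\hat g$ be the pullbacks of functions $f,g$ of $U$, and put $\xi=E_Rf$ and $\eta=E_Rg$.

A variation $\delta Z=zZ$ gives $a^{-1}\delta a=(\Ad_{a^{-1}}z)_>$. Therefore
\[
E_R\hat f=\Ad_H\xi-\zeta_f,\qquad E_L\hat f=E_Lf-\Ad_{Z^{-1}}\zeta_f,\qquad\zeta_f=\Ad_a\gamma^*\xi_< .
\]
Since $\Ad_{Z^{-1}}\zeta_f\in\mathfrak n_+$, we get
\begin{equation}\label{e:one}
\langle R^cE_L\hat f,E_L\hat g\rangle=\langle R^cE_Lf,E_Lg\rangle-\langle\zeta_f,\Ad_H\eta\rangle .
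\end{equation}
Put $\iota=\Ad_HR^0\xi-\Ad_aR_0\xi_0\in\mathfrak n_+$, and define $\kappa\in\mathfrak n_+$ by $\kappa=\gamma(\kappa+\iota)$. The algebra $\mathfrak g^*$ contains $(\nu,\gamma\nu)$ for all $\nu\in\mathfrak n_+$, so it is normalized by $(a,H)$. Hence it contains
\[
\Ad_{(a,H)}\bigl(R_0\xi_0-\gamma^*\xi_<,\ R^0\xi-\xi\bigr)+(\kappa+\iota,\kappa).
\]
The difference of the two components is $E_R\hat f$. So the first component gives $RE_R\hat f=\Ad_HR^0\xi-\zeta_f+\kappa$. Moreover $\langle\zeta_f,\zeta_g\rangle=0$, and
\[
\langle\Ad_HR^0\xi+\kappa,\zeta_g\rangle=\langle\iota+\kappa,\zeta_g\rangle=\langle\gamma(\iota+\kappa),\Ad_H\eta\rangle=\langle\kappa,\Ad_H\eta\rangle .
\]
It follows that $\langle RE_R\hat f,E_R\hat g\rangle=\langle R^0\xi,\eta\rangle-\langle\zeta_f,\Ad_H\eta\rangle$. Subtracting this from~\eqref{e:one} settles this case. Transposition settles the case where $\bg^r$ is trivial.

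A generic point of $D(\GL_n)$ is a product $(U,U)(b_+,b_-)(U',U')$ with $U\in B_-$, $U'\in B_+$ and $b_\pm\in B_\pm$. For the trivial pair, the three factors range over Poisson subvarieties. Since $a(X)=a(U)$ and $b(Y)=b(U')$, the map $h_{\bg}$ acts on the outer factors by the two one-sided maps. Multiplication is Poisson, so $h_{\bg}$ is Poisson on $D(\GL_n)$, and hence on $V$.
\end{proof}

\begin{proposition}\label{p:phi}
The map $\Phi:V_{\bg^S}\dashrightarrow V_{\bg}$ is Poisson.
\end{proposition}
\begin{proof}
Let $H_S,H_S'$ be the factors of $h_{\bg^S}$ at $(X,Y)$, and let $H,H'$ be the factors of $\Phi$ at the image point. There we have $a_S=H_Sa(X)\pr_S(H_Sa(X))^{-1}$. Hence $\gamma_r(HH_Sa(X))=HH_S$. The column side is symmetric, so $h_{\bg}=\Phi\circ h_{\bg^S}$. By Proposition~\ref{p:h}, it remains to show that $h_{\bg^S}$ is dominant.

A preimage of a point with blocks $l,l'$ is given by $H_S\in N_+(S')$ and $H_S'\in N_-(S^*)$ such that, blockwise,
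\[
H_SB_-=\gamma_r\bigl(l\,H_S'^{-1}B_+\bigr),\qquad H_S'^{-1}B_+=\gamma_c^{-1}\bigl(l'^{-1}H_SB_-\bigr)
\]
as points of the flag varieties. In other words, we need a flag at each vertex of each polygon, such that the $A_j$ carry these flags to one another and each of them is transverse to the standard flag. Flags with the first property always exist, because every automorphism of $\GL_k$ preserves a Borel subgroup \cite[Theorem 7.2]{st}. A generic gauge transformation makes them transverse. So the required flags exist on a dense $\mathcal G$-invariant constructible subset of $\A$. By Lemma~\ref{l:subm}, they exist at a generic point of $V$.
\end{proof}

Call the minors $p_i$, $i\in\Gamma_1^r\setminus S$, and $q_j$, $j\in\Gamma_2^c\setminus S'^*$, \emph{marked}. Let $V^\flat$ be the set where they are nonzero. Write $\Phi=\Phi''\circ\Phi'$, where $\Phi'(X,Y)=(HX,HY)=:(X',Y')$.

\begin{proposition}\label{p:open}
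The map $\Phi$ is an open embedding on $V^\flat$. The complement of its image consists of one prime divisor for each marked minor, and none of these divisors is Poisson. The divisor for $p_i$ is the image of $E_i=\{p_i(X')=0\}$ under $\Phi''$, which is a local isomorphism at the generic point of $E_i$.
\end{proposition}
\begin{proof}
\emph{Regularity.} By Cramer's rule, the block column of $a_S(X)$ that starts in column $i+1$ has denominator $p_i$. So $\gamma_r(a_S(X))$ has only marked denominators. The same holds for $\gamma_c^*(b_S(Y))$, and $\Phi$ is regular on $V^\flat$. Since $a_S(X')=Ha_S(X)\pr_S(H)^{-1}$, the first equation in~\eqref{e:H} is equivalent to
\begin{equation}\label{e:inv}
H=\gamma_r(a_S(X'))\,\gamma_r(\pr_SH).
\end{equation}
By~\eqref{e:lang}, $\Phi'$ is therefore an automorphism of the set where the marked $p_i$ are nonzero. We also see that $H\in\gamma_r(a(X'))N_+(S')$.

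\emph{A neighbourhood of $E_i$.} Write $(X',Y')$ as in~\eqref{e:gauss}, so that $E_i$ is given by $p_i(v)=0$. Near the generic point of this Schubert divisor we have $a(b_+v)=n_0\sx_i(1/\varepsilon)$. Here $\varepsilon$ is a local equation of $E_i$, the matrix $n_0\in N_+$ is regular with $(n_0)_{i,i+1}=0$, and neither depends on $u$. Put $j=\gamma_r(i)$. Up to the left action of $N_+(S')$, we obtain
\begin{equation}\label{e:near}
(X,Y)=(\tilde ub_+v,\ \tilde ub_-v),\qquad \tilde u=\sx_j(-1/\varepsilon)\,u'',\qquad u''=\gamma_r(un_0)^{-1}u .
\end{equation}
By~\eqref{e:lang}, we may use $u''$ instead of $u$ as a coordinate. So on $E_i$ it is a generic element of $N_+$.

\emph{Injectivity.} Let $O_j$ be the span of the last $n-j$ coordinate vectors, and let $O'_i$ be the span of the first $i$. Put $F_j=HO_j$ for $j\notin S'$ and $F_i'=H'^{-1}O_i'$ for $i\notin S^*$. Let $(\hat X,\hat Y)=\Phi''(X',Y')$.

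If $j\notin\Gamma_2^r$, then $F_j=O_j$. If $j=\gamma_r(i)$, then $F_j$ is the image of $\hat XF'_{i^*}=Ha_S(X)O_i$ under the rational map of Grassmannians $zO_i\mapsto\gamma_r(z)O_j$, $z\in N_+$. Symmetrically, $F_i'$ is either $O_i'$ or a rational function of $\hat Y^{-1}F_{\gamma_c(i)^*}$. This recursion follows $\sigma^{-1}$ along nonperiodic points, so it terminates. Hence $(\hat X,\hat Y)$ determines all the $F_j$. The flag $(\hat Y^{-1}F_j)$ determines $\gamma_c^*(b_S(YH'))$, and so it determines $H'$ by the transposed form of~\eqref{e:inv}.

Thus $\Phi''$ is injective on the open set $W$ where all the rational maps just used are regular. An injective morphism between smooth varieties of the same dimension is an open embedding. The set $W$ contains $\Phi'(V^\flat)$.

It also contains the generic point of each $E_i$. Indeed, a rational map to a Grassmannian is regular at the generic point of a divisor. By~\eqref{e:near}, on $E_i$ each subspace $Y'^{-1}F_j$ is the image of a coordinate subspace under $(u''b_-v)^{-1}$. As $u''$ is generic, it lies in the open $N_-$-orbit, where the column maps are regular.

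\emph{The divisors.} We have found one divisor outside $\Phi(V^\flat)$ for each marked $p_i$. Transposition gives one for each marked $q_j$. By~\eqref{e:near}, the only marked minor of $(X,Y)$ that vanishes along such a divisor is its own. So these divisors are distinct. Counting units on $V^\flat$ shows that there are no others.

The map $\Phi'$ is the map $\Phi$ of the pair formed by $\bg^r$ and the periodic part of $\bg^c$. So $\Phi''$ is a Poisson map from the bracket of that pair to the bracket of $\bg$. We compute the Hamiltonian field of $p_i$ on $E_i$ for that pair. There $x=X'\nabla p_i$ lies in $\mathfrak n_+$ and has a nonzero $(i,i+1)$ entry. So~\eqref{e:lam} gives $\lambda=-(1-\gamma_r)^{-1}\gamma_rx\ne0$. The matrix $\nabla p_i\,X'$ lies in the Lie algebra of $U_+(\Pi\setminus i^*)$, and $i^*\notin S^*$, so $\rho=0$. Hence $E_i$ is not Poisson.
\end{proof}

\section{Completeness and compatibility}\label{s:complete}
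In this section $\bg$ is untwisted. The divisors $C(E,r)$ will be the zero sets of the $c$-functions of $\mathcal B$ and of the polygons.

\subsection{The periodic part}
\begin{proposition}\label{p:per}
The chart $\T_S$ is good for $\bg^S$. Its frozen divisors are given by the $c$-functions, the $p_i$ with $i\notin S$, and the $q_j$ with $j\notin S'^*$.
\end{proposition}
\begin{proof}
The chart is log-canonical by Lemmas~\ref{l:poly} and~\ref{l:br}. Let $\omega$ be its log form. We go through the boundary divisors.

\emph{Case 1: divisors that meet $K\times\core$.} This variety is factorial and has the same units as $\core$. By counting units, the number of prime divisors on which some non-side polygon variable vanishes equals the number of these variables. None of the variables is a unit. By Lemma~\ref{l:subm}, they have no common or multiple zeros. So each of them defines one prime divisor.

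The $c$-functions of $\mathcal B$ and of the polygons are affine coordinates, so $\omega$ has poles along their zero sets. The divisor of an inner variable $f$ has a relation by Lemma~\ref{l:poly}(b), and the ratios $c_{r-1}c_{r+1}/c_r^2$ are Casimirs by~\eqref{e:ker}.

On $\{f=0\}\subset\A$, the covector $df$ has weight zero. This hypersurface is not gauge invariant, since otherwise $f$ would be algebraically dependent on the determinants and the $c_r$. By~\eqref{e:ker} and Lemma~\ref{l:subm}, the divisor is not Poisson.

All other boundary divisors lie outside $K\times\core\supset\T_0$. So they are boundary divisors of $\T_0$.

\emph{Case 2: other divisors that meet $K\times V_1$.} Such a divisor has the form $E=K\times E_1$. It is mutable for $\T_0$, since every standard frozen divisor that meets $V^\circ$ also meets $K\times\core$. The coordinates of $K$ are independent over $\C(E_1)$, so the standard relation $P=\sum m_r$ of $E$ can be written in core monomials. It is then also a relation for $\T_S$. For $\varphi_{11}$, the Casimir condition holds by~\eqref{e:br}, because the ratios $c_{r-1}c_{r+1}/c_r^2$ are invariant under left and right multiplication by $\GL_n$.

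Take a core monomial $\phi$ of nonzero order along $E$. The function $\{\log\phi,P\}$ does not vanish on $E$ for the standard bracket. By Lemma~\ref{l:br}(c), it does not vanish for $\bg^S$ either. If $E$ were Poisson, the field $\{\log\phi,\cdot\}$ would be regular along $E$ and tangent to it. So $E$ is not Poisson.

\emph{Case 3: the zero set $E$ of a side variable $e$ in $V^\circ$.} The numerator of $e$ is a minor of $X$ or $Y$ that is neither a corner minor nor a trailing principal minor. So $E$ is prime, meets $V^\times$, and is a mutable divisor of $\T_0$ with $d=1$. As in Case 1, it is not Poisson for $\bg^S$.

Let $y=y_1\mu$ be the standard plain monomial that is constant on $E$. Here $y_1$ is a core monomial, and $\mu$ is a monomial in the minors $g_{ab}(l_C)$ and $h_{ab}(l'_{\gamma_rC})$, $a\ne b$. Both $E$ and $y_1$ are $K$-invariant, so $\mu|_E$ is $K$-invariant. The $g_{ab}$ are left $N_+$-invariant and the $h_{ab}$ are right $N_-$-invariant, while $K$ supplies all translations on the opposite sides. Hence $\mu$ is constant on the $(N_+,N_-)$ double cosets of the blocks that occur on $E$. Being semi-invariant under diagonal matrices, $\mu$ restricts on $\{e=0\}\subset\A$ to a character of the torus parts of the blocks.

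By Lemma~\ref{l:poly}(c), $\mu$ agrees on $\{e=0\}$ with a monomial $\mu'$ in the triangle functions other than $e$. These do not vanish on $E$, by Lemma~\ref{l:subm}. So the plain monomial $y_1\mu'$ of $\T_S$ is constant on $E$.

Suppose that $y_1\mu'$ is constant on $V$. Then $\mu'$ involves only side variables. But on $\{e=0\}$ the minors occurring in $\mu$ and the other side variables are algebraically independent. Indeed, the only relation among the standard variables of $\GL_k$ on this divisor is the exchange binomial of $e$, which involves off-diagonal minors of both types $g$ and $h$. So $\mu$ and $\mu'$ are constant, and then so is $y$. This is a contradiction. Hence $y_1\mu'$ gives a relation.

\emph{Case 4: the divisors outside $V^\circ$.} These are given by the $p_i$ with $i\notin S$ and the $q_j$ with $j\notin S'^*$. Let $\Theta$ be the product of the proper lower left corner minors of the blocks of $l$ and the proper upper right corner minors of the blocks of $l'$. Compare $\omega$ with the log form $\omega_0$ of $\T_0$ on the fibres of~\eqref{e:fibre}. The first is the Haar form of the angles times a monomial in the polygon variables. The second is the Haar form of $K$ divided by the corner minors of $\kappa_\pm$. Hence
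\[
\omega=\mu\,\Theta\,\omega_0,
\]
where $\mu$ is a monomial in the polygon variables. Rescaling a block preserves the angles, so $\mu\Theta$ has degree $0$ in each block.

The form $\Theta\omega_0$ has order $0$ along the divisors of all the polygon variables. The form $\omega$ has order $-1$ along those of the $c_r$, and order $0$ along the others by Lemma~\ref{l:order}. So $\mu$ is a monomial in the determinants divided by $\prod c_r$.

By the Cauchy--Binet formula, we can multiply each $c_r$ by determinants so that it becomes a sum of products containing one minor from each block of its cycle. For a given block, this minor has size $r$ for all $r$, or size $k-r$ for all $r$. Then $\prod_{r=1}^{k-1}c_r$ and $\Theta$ both have degree $\binom k2$ in each block. Therefore $\omega=\const\cdot\Theta\,\omega_0/\prod c_r$. Clearing the denominators of the Schur complements, we find
\[
\omega=\const\cdot\frac{\prod_{i\in S}p_i\prod_{j\in S'^*}q_j}{\prod\tilde c_r}\;\omega_0
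\]
with regular functions $\tilde c_r$. Along each divisor in question, $\omega_0$ has a pole and the fraction has no zero. So these divisors are frozen.
\end{proof}

\subsection{The marked divisors}
\begin{proposition}\label{p:marked}
The chart $\Phi(\T_S)$ is good for $\bg$. The divisors of Proposition~\ref{p:open} are mutable, with $d=1$.
\end{proposition}
\begin{proof}
We have $\T_S\subset V^\flat$, and $\Phi$ is a Poisson open embedding on $V^\flat$. So Proposition~\ref{p:per} covers all boundary divisors that meet $\Phi(V^\flat)$. The others are not Poisson, and it remains to find their relations. We do this for a marked $p_i$, using only Lusztig coordinates and the diagonal of $b_+$. The case of $q_j$ then follows by transposition. Core monomials are $K$-invariant, so we may evaluate them at the point~\eqref{e:near}.

The order along $E_i$ induces a valuation on functions of $\tilde u$. For a reduced word that starts with $j$, the first Lusztig coordinate has a simple pole, and the others restrict to independent functions on $E_i$. So the log form has a pole, and the valuation is monomial for every word.

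Let $M$ and $M'$ be the minors of $\tilde u$ in the last $j$ columns and in the rows $[1,j]$ and $[1,j-1]\cup\{j+1\}$, respectively. By~\eqref{e:near}, $M$ has a pole along $E_i$, while $M-\tilde u_{j,j+1}M'$ does not. Since $M$ is a monomial, $\ini(\tilde u_{j,j+1})\ini(M')$ is a monomial. The entry $\tilde u_{j,j+1}$ is the sum of the Lusztig coordinates attached to the letter $j$. So $\ini(\tilde u_{j,j+1})$ is a single coordinate $t$. It is a core coordinate because $j\notin S'$, and $\varepsilon t=-1$ on $E_i$.

The valuation induced on functions of $v$ is the order along $p_i(v)=0$, which is also monomial. Let $p'$ be the minor of $v$ in the rows $\{i\}\cup[i+2,n]$ and the columns $[1,n-i]$. The Desnanot--Jacobi identity gives $p'p''\equiv\pm p_{i-1}p_{i+1}$ modulo $p_i$, for another minor $p''$. Here all minors are evaluated at $v$, and $p_0=p_n=1$. The right-hand side is a monomial of order $0$, so $\ini(p')$ is a monomial. Both $p'$ and $p_i$ are invariant under the right action of $N_-(S^*)$, so they involve only the coordinates of $v'$.

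By Cramer's rule, $1/\varepsilon=a(b_+v)_{i,i+1}$ differs from $\alpha_i(b_+)\,p'/p_i$ by a regular function. Here $\alpha_i(b_+)$ is the ratio of the $i$th and $(i+1)$st diagonal entries. Consequently
\[
\frac{t\;p_i(v)}{\alpha_i(b_+)\,\ini(p')}=-1\quad\text{on }E_i .
\]
The left-hand side is a nonconstant plain core monomial.
\end{proof}

\subsection{The final proof}
\begin{proof}[Proof of Theorem~\ref{t:main}]
The chart $\Phi(\T_S)$ does not depend on $R_0^r$ and $R_0^c$. Propositions~\ref{p:crit} and~\ref{p:marked} give (ii), (iv) and full rank.

The frozen variables come from the $k_{\bg^r}+k_{\bg^c}$ minors $p_i$, $i\notin\Gamma_1^r$, and $q_j$, $j\notin\Gamma_2^c$, from the $c$-functions of the polygons, and from the $e$ determinants and $c$-functions of $V$. An untwisted cycle consists of $k-1$ orbits of $\sigma$ and contributes $k-1$ functions $c_r$. This proves (i).

The torus in (iii) rescales the core coordinates. It acts on the blocks through $\mathcal G$, so it also rescales the polygon variables. Conjugation by $\mathcal H_{\bg^\ell}$ commutes with $\gamma_\ell$, so $\Phi$ is equivariant. Thus the torus preserves the chart. Its action has finite kernel, and (iii) follows.
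\end{proof}

If $S=\emptyset$, the only relation with $d>1$ is that of $\varphi_{11}$ on $D(G)$. The $\varphi$- and $c$-functions are invariant under $\Phi$, so this relation is the one in~\cite{double,mult}, and no normalization takes place.

\section{Case of twisted pairs}\label{s:twist}
\begin{lemma}\label{l:hom}
Let $\mathcal F$ be a Poisson field over $\C$ with a log-canonical system of free generators, and let $\mathcal Z$ be its field of Casimirs. Let $a_1,\dots,a_k\in\mathcal F^\times$. Suppose that $\mathcal F$ is also freely generated by common eigenvectors of the derivations $\{\log a_i,\cdot\}$, with eigenvalues in $\C$. Then $\mathcal F$ is purely transcendental over an algebraic extension $\mathcal K$ of $\mathcal Z(a_1,\dots,a_k)$.
\end{lemma}
\begin{proof}
Let $z_j$ be the log-canonical generators, and let $\omega$ be their log form. The flows of the $\{\log a_i,\cdot\}$ rescale the second system of generators, and their Zariski closure is a torus. This torus preserves the bracket and $\omega$, because the derivations do.

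Let $\nu$ be a primitive one-parameter subgroup of the torus. Write $\mathcal F=\mathcal F^\nu(s)$ with $s$ of weight $1$. The invariant form $\omega$ is the product of $d\log s$ and a form on $\mathcal F^\nu$. So it has a pole at $s=0$, and the $s$-adic valuation is monomial in the $z_j$.

Let $\bar z_j$ be the lowest term of $z_j$ as a series in $s$. The lowest term of a Laurent polynomial $P(z)$ is then $\ini(P)(\bar z)$. A $\nu$-homogeneous element of $\mathcal F$ equals its own lowest term, so it lies in $\C(\bar z)$. Hence the $\bar z_j$ freely generate $\mathcal F$. They are log-canonical, since the bracket is $\nu$-invariant. Passing to lowest terms preserves homogeneity with respect to the other one-parameter subgroups. Repeating the procedure, we may assume that the $z_j$ are eigenvectors of the torus.

Now each $a_i$ is a common eigenvector of the fields $\{\log z_j,\cdot\}$. These fields generate a dense subgroup of a subtorus of the coordinate torus, and the invariants of this subtorus form $\mathcal Z$. So $\mathcal Z$ is generated by monomials, and each $a_i$ is a Casimir times a monomial. Saturate the lattice spanned by all these monomials, and let $\mathcal K$ be the field it generates.
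\end{proof}

\subsection{The Casimirs}
Let $\bg$ be twisted. By Propositions~\ref{p:phi} and~\ref{p:open}, we may assume that $\bg=\bg^S$. Fix a twisted cycle, so that $k\ge3$, and put $m=\lfloor k/2\rfloor$. Let $Q$ be the upper triangular matrix attached to this cycle, with entries $x_{ij}$ above the diagonal and $a_1,\dots,a_k$ on the diagonal.

Take the free generators of $\mathcal F=\C(V)$ from Section~\ref{s:core}. Let $\mathcal F_0$ be generated by all of them except these $x_{ij}$. The trailing principal minors of $Q$ are the side minors of $A_1\cdots A_N$, up to sign. So $a_i\in\mathcal F_0$, and after a monomial change of generators, $a_2,\dots,a_k$ are among the free generators of $\mathcal F_0$. The product $a_1\cdots a_k$ is a core monomial.

The characteristic polynomial of $M=Q^{-1}Q^t$ is self-reciprocal up to sign. Let $s=(s_1,\dots,s_m)$ be its independent coefficients, and put $\mathcal F_1=\mathcal F_0(s)$. Over $\C$, a generic bilinear form is an orthogonal sum of $M$-invariant planes and at most one line, and it is determined by $s$ up to congruence.

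\begin{lemma}\label{l:cas}
The $s_j$ are Casimirs, and every Casimir is algebraic over $\mathcal F_1$.
\end{lemma}
\begin{proof}
The first claim follows from~\eqref{e:ker}. Consider the functions $\phi=x_{ij}^2/(a_ia_j)$. Both $\phi$ and $\phi+1$ are semi-invariants of $A_1\cdots A_N$ of weight zero. By Lemmas~\ref{l:poly} and~\ref{l:br}, both are log-canonical with every generator of $\mathcal F_0$. This forces $\{\phi,\mathcal F_0\}=0$. So the fields $\{\phi,\cdot\}$ are derivations of $\mathcal F$ over $\mathcal F_1$.

By~\eqref{e:ker}, a linear combination of these fields vanishes only if the same combination of the $d\phi$ lies in the span of the $ds_j$. So they span a space of dimension $\binom k2-m$, which is the space of all derivations of $\mathcal F$ over $\mathcal F_1$. Every Casimir is killed by all of them.
\end{proof}

\subsection{The obstruction}
We use the following standard facts on quadratic forms in characteristic $0$ \cite[Chapters VI, IX, X]{lam}.
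\begin{itemize}
\item An isotropic Pfister form is hyperbolic.
\item If $\pi$ is anisotropic over a field $L$, then $\pi\otimes\langle1,t\rangle$ is anisotropic over $L((t))$. This is Springer's theorem.
\item A class in the Witt group $W(L(z_1,\dots,z_e))$ comes from $W(L)$ if its second residue vanishes at every discrete valuation trivial on $L$. This follows from Milnor's exact sequence by induction on $e$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t:twist}]
Suppose that $\mathcal F$ has log-canonical free generators. By Lemmas~\ref{l:poly} and~\ref{l:br}, the $a_i$ are log-canonical with all the generators from Section~\ref{s:core}. Lemmas~\ref{l:hom} and~\ref{l:cas} then show that
\begin{equation}\label{e:rat}
\begin{gathered}\mathcal F\text{ is purely transcendental over a field }\mathcal K\supset\C(a,s)\\ \text{whose elements are algebraic over }\mathcal F_1 .\end{gathered}
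\end{equation}

\emph{Step 1: a base change.} Let $\mathcal Y$ be the $\mathcal F_1$-variety of upper triangular matrices with diagonal $a$ and invariants $s$. It is the generic fibre of a polynomial map, so it is smooth. Its function field is $\mathcal F$.

Take new indeterminates $\chi_1,\dots,\chi_m$. Let $Q_0$ be the matrix with diagonal $a$, with $\chi_j$ in position $(2j-1,2j)$, and with zeros elsewhere. Its characteristic polynomial is
\[
(t-1)^{k-2m}\prod_{j=1}^m(t^2-\tau_jt+1),\qquad\tau_j=2-\frac{\chi_j^2}{a_{2j-1}a_{2j}} .
\]
Up to a square, $\tau_j^2-4$ equals $d_j=\chi_j^2-4a_{2j-1}a_{2j}$. Put $d=d_1$ and
\[
L_0=\C\bigl(a,\chi_j,\sqrt{d_j/d}\,\bigr)\ \subset\ L=\mathcal F_0\bigl(\chi_j,\sqrt{d_j/d}\,\bigr).
\]
By means of $s\mapsto s(Q_0)$, these are finite extensions of $\C(a,s)$ and of $\mathcal F_1$, respectively. Let $\mathcal Y'$ be the component of $\mathcal Y_L$ that contains $Q_0$. It is smooth and has an $L$-point, so $L$ is algebraically closed in $L(\mathcal Y')=\mathcal FL$. In particular, $\mathcal K\subset L$.

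\emph{Step 2: a Pfister form.} Let $Q$ be an upper triangular matrix with diagonal $a$ and invariants $s$ over a field containing $L_0$. Put $q(v)=v^tQv$. The form $q$ is nondegenerate, because $Q+Q^t=Q(1+M)$, and $M$ is an isometry of it. The factors of the characteristic polynomial split $q$ into an orthogonal sum $q_1\perp\dots\perp q_r$, where $r=\lceil k/2\rceil\ge2$. Choose a nonzero value $b_j=q_j(v_j)$ of each summand. On the $j$th plane,
\[
q(xv_j+yMv_j)=b_j(x^2+\tau_jxy+y^2),
\]
so $q_j\cong b_j\langle1,-d\rangle$. If $k$ is odd, the last summand is $\langle b_r\rangle$. Put
\[
\pi(Q)=\langle1,-d\rangle\otimes\bigotimes_{j<r}\langle1,b_j/b_r\rangle .
\]
Each $b_j$ is determined up to a value of $\langle1,-d\rangle$, so $\pi(Q)$ is well defined. It contains $b_r^{-1}q$ as a subform. Hence $\pi(Q)$ is hyperbolic whenever $q$ is isotropic.

\emph{Step 3: the generic form is constant.} Let $Q$ be the generic matrix, viewed over $\mathcal FL_0$. Take a discrete valuation of this field that is trivial on $L_0$.

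If all the $x_{ij}$ are integral, the orthogonal decomposition is defined over the valuation ring, and its summands are unimodular. The $b_j$ can then be chosen to be units, so the second residue of $\pi(Q)$ vanishes.

If some $x_{ij}$ has a pole, then $x_{ij}^2-4a_ia_j$ is a square in the completion. So $q$ is isotropic on a coordinate plane over the completion, and $\pi(Q)$ is hyperbolic there. The residue vanishes again.

By~\eqref{e:rat}, the field $\mathcal FL_0$ is purely transcendental over $\mathcal KL_0\subset L$. So over $L(\mathcal Y')$ the class of $\pi(Q)$ comes from a class $\pi_0\in W(L)$.

Now put $L'=L((t))$, and let $Q'\in\mathcal Y'(L')$. As in the integral case, $\pi(Q)$ extends to a unimodular form over the regular local ring of $\mathcal Y'_{L'}$ at $Q'$, with fibre $\pi(Q')$. Taking first residues along a regular system of parameters, we find that $\pi(Q')=\pi_0$ in $W(L')$. Thus the class of $\pi(Q')$ does not depend on $Q'$.

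\emph{Step 4: two points with different forms.} At $Q_0$ we can take $b_j=a_{2j}$ for $j\le m$, and $b_r=a_k$ if $k$ is odd. The field $\mathcal F_0$ is freely generated by $b_1,\dots,b_m$ over a subfield $\mathcal F_{00}$ that contains all the products $a_{2j-1}a_{2j}$, and also $a_k$ if $k$ is odd. The $d_j$ are independent modulo squares in $\mathcal F_{00}(\chi_j)$, so $d$ is not a square in $\mathcal F_{00}(\chi_j,\sqrt{d_j/d})$. The ratios $b_j/b_r$, $j<r$, are part of a system of free generators of $L$ over this field. By Springer's theorem, $\pi(Q_0)$ is anisotropic over $L$ and over $L'$.

For the second point, we change only the last three rows and columns of $Q_0$ if $k$ is odd, and the last four if $k$ is even. Number them from $1$. Put $x_{12}=x$, $x_{13}=y$ and $x_{23}=z$. In the even case, also put $x_{34}=w$ and $x_{14}=x_{24}=0$. Let $\mu=a_3x^2+a_2y^2+a_1z^2-xyz$. In the two cases, the determinant of $Q-\zeta Q^t$ on this block equals
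\begin{gather*}
(1-\zeta)\bigl(a_1a_2a_3(1-\zeta)^2+\zeta\mu\bigr),\\
a_1a_2a_3a_4(1-\zeta)^4+\zeta(1-\zeta)^2(a_4\mu+a_1a_2w^2)+\zeta^2x^2w^2 .
\end{gather*}
So the invariants do not change if we fix $\mu$ in the odd case, and $xw$ and $a_4\mu+a_1a_2w^2$ in the even case. This defines a surface
\[
a_2y^2-xyz+a_1z^2=c-a_3x^2-c'x^{-2},\qquad x\ne0,
\]
with $c,c'\in L$. It is irreducible and contains $Q_0$, so it lies in $\mathcal Y'$.

Put $x=1/t$. The binary form on the left becomes hyperbolic over $L'$, so the equation has a solution. We obtain a point $Q_1\in\mathcal Y'(L')$ with an entry that has a pole. As in Step 3, $\pi(Q_1)$ is hyperbolic. Since $\pi(Q_0)$ is anisotropic, this contradicts Step 3.
\end{proof}

\section{Selected examples}\label{s:ex}
\subsection{A non-oriented triple, $n=5$}
Let $\bg^r=\bg^c$ be given by $1\mapsto4$, $2\mapsto3$. The pair is aperiodic but not oriented. Theorem~\ref{t:main} gives a structure with $10$ frozen variables on the Drinfeld double of $\GL_5$.

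\subsection{Opposite Cremmer--Gervais triples}
Let $\gamma_r(i)=i+1$ on $[1,n-2]$ and $\gamma_c=\gamma_r^{-1}$. Then $\sigma$ is the identity on $S=[1,n-2]$, so there is one untwisted cycle, with $k=n-1$. This is the pair studied on $\GL_n$ in~\cite{cg}. On $D(\GL_n)$ we obtain $2n+1$ frozen variables and two generalized exchange relations, of degrees $n$ and $n-1$.

\subsection{Twisted pairs, $n=5$ and $n=10$}
For $n=5$, let $\gamma_r$ be $1\mapsto4$, $2\mapsto3$, and let $\gamma_c$ be $3\mapsto1$, $4\mapsto2$. Then $\sigma$ interchanges $1$ and $2$, so the pair is twisted.

For $n=10$, let $\bg^r=\bg^c$ be given by
\[
1\mapsto3,\qquad2\mapsto4,\qquad8\mapsto7,\qquad9\mapsto6 .
\]
Then $\sigma(1)=(\gamma^{-1}(7))^*=2$ and $\sigma(2)=(\gamma^{-1}(6))^*=1$. By Theorem~\ref{t:twist}, neither the Poisson--Lie group $\SL_{10}$ defined by this triple nor its Drinfeld double has a compatible generalized cluster structure.

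\end{document}
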